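\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pim}{\Pi^{(m)}}
\DeclareMathOperator{\supp}{supp}

\title[An elementary proof of restricted projections]{An elementary proof of the restricted projection theorem in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a smooth non-degenerate curve in $\R^n$ and a Borel set $E$. Gan, Guo and Wang showed, by Fourier decoupling, that projecting $E$ to almost any $m$-th order tangent space of the curve gives a set of dimension $\min\{\dim(E),m\}$. We give a short proof, for all $m$ and $n$, that uses no Fourier analysis. It consists of three applications of Fubini's theorem and a minimum principle for a Lipschitz function of $n$ variables.
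\end{abstract}

\maketitle

\section{Introduction}

Write $P_V$ for the orthogonal projection of $\R^n$ onto an $m$-dimensional subspace $V$, and $\dim$ for Hausdorff dimension. Every Borel set $E\subset\R^n$ satisfies
\begin{equation}\label{trivial}
\dim(P_V(E))\le \min\{\dim(E),m\},
\end{equation}
and by the theorems of Marstrand \cite{Mar54} and Mattila \cite{Mat75} equality holds for almost every $V$. The restricted projection problem asks when equality remains typical within a thin family of subspaces. Some curvature is needed: a line orthogonal to every member of the family is always collapsed to a point.

F\"assler and Orponen \cite{FO14} proposed a sufficient condition in $\R^3$. They considered $C^2$ curves $\eta$ on the unit sphere with $\eta,\eta',\eta''$ everywhere linearly independent, and conjectured equality in \eqref{trivial} for almost all of the lines $\R\eta(\theta)$ and almost all of the planes $\eta(\theta)^\perp$. For lines, K\"aenm\"aki, Orponen and Venieri \cite{KOV25} proved this when $\eta$ is a circle, and Pramanik, Yang and Zahl \cite{PYZ22} proved it in general; see also Gan, Guth and Maldague \cite{GGM24}. The case of planes is due to Gan, Guo, Guth, Harris, Maldague and Wang \cite{GGG26}.

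\medskip

This paper concerns the extension to all dimensions found by Gan, Guo and Wang \cite{GGW24}. A smooth curve $\gamma:[-1,1]\to\R^n$ is called \emph{non-degenerate} if $\gamma'(\theta),\dots,\gamma^{(n)}(\theta)$ form a basis of $\R^n$ for each $\theta$. Its $m$-th order tangent space at $\theta$ is the span of the first $m$ of these vectors, and $\pim_\theta$ stands for the orthogonal projection onto that space.

\begin{theorem}[Gan--Guo--Wang]\label{main}
Suppose that $n\ge2$, that $1\le m\le n$, and that $\gamma:[-1,1]\to\R^n$ is smooth and non-degenerate. For each Borel set $E\subset[0,1]^n$,
\[
\dim(\pim_\theta(E))=\min\{\dim(E),m\}\qquad\text{for almost every }\theta\in[-1,1].
\]
\end{theorem}

The proof in \cite{GGW24} separates high and low frequencies. It treats the low ones by induction, and the high ones by an iterated frequency decomposition together with the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG16}. The same scheme underlies the $p$-adic version of Johnsrude and Lin \cite{JL24} and the positive measure theorem of Jeon and Oh \cite{JO26}. For $m=1$, Zahl \cite{Zah26} gave a geometric proof through maximal estimates for plane curves. For general $m$ and $n$ we know of no earlier proof that avoids decoupling.

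We prove Theorem \ref{main} from Frostman's lemma and basic measure theory. The argument treats all $m$, $n$ and $\gamma$ at once, with no induction on scales or on the dimension. We record the masses of boxes of all shapes around one point in a single function. Fubini's theorem gives three inequalities for this function, and these inequalities force the heaviest box, in a suitably weighted sense, to be comparable to a ball.

Several ingredients are borrowed. Cohen, Pohoata and Zakharov \cite{CPZ24} study point-line incidences by encoding rectangles of all side ratios in a limiting Lipschitz function, and they also select a rectangle of maximal weighted mass. Submodularity for boxes is a form of Shannon's entropy inequality; it was used in projection theory by B\'enard and He \cite{BH24}, see also \cite[Lemma 7.10]{BHZ25}. Claim \ref{moving} is a localized form of Kaufman's transversality argument \cite{Kau68}. Our boxes are relatives of the tangency rectangles of Wolff \cite{Wol97} and Zahl \cite{Zah26}, and of the duals of the frequency boxes in \cite{GGW24}. The telescoping of a bounded monotone quantity in Section \ref{sec:min} is familiar from entropy arguments such as Hochman's \cite{Hoc14}. Finally, two observations suggested that an elementary proof should exist: \cite{GGW24} needs decoupling only for large exponents, and for large exponents Karatsuba's classical argument gives nearly sharp decoupling \cite{CHL24}. The new step is the minimum principle, Proposition \ref{minimum}.

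\medskip

\noindent{\bf Notation.}
\begin{enumerate}
\item $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $n$ and $\gamma$. Balls $B(x,r)$ are closed.
\item $e_1,\dots,e_n$ is the standard basis and $\one=(1,\dots,1)$. For $a,b\in\R^n$, the relation $a\le b$, the maximum $a\vee b$ and the minimum $a\wedge b$ are taken coordinate by coordinate.
\item The \emph{gaps} of $a\in\R^n$ are $g_i(a):=a_i-a_{i+1}$ for $1\le i<n$. An index $j<n$ is \emph{leading} for $a$ if $0\le g_i(a)\le g_j(a)$ for all $i<n$.
\item For a Borel probability measure $\mu$ on $\R^n$, we let $\PP_\mu$ be the product of $\mu$ and normalized Lebesgue measure on $[-1,1]$. Integrals against $\mu$ are taken over $\supp(\mu)$, where every neighborhood has positive mass.
\end{enumerate}

\section{Idea of the proof}

Fix $n$, $m$ and $\gamma$. As in \cite{GGW24}, the theorem follows from an estimate at a single scale.

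\begin{theorem}\label{discrete}
Given $0<\beta<\min\{\alpha,m\}$, there is $\epsilon\in(0,1)$ with the following property. Let $0<\delta<\epsilon$, and let $\mu$ be a Borel probability measure on $[0,1]^n$ with
\begin{equation}\label{frostman}
\mu(B(x,r))\le\delta^{-\epsilon}r^\alpha\qquad\text{for all }x\in\R^n,\ r\ge\delta.
\end{equation}
Then $\PP_\mu(G)\le\delta^\epsilon$, where
\begin{equation}\label{bad}
G:=\Big\{(x,\theta):\ \mu\big(\{y:|\pim_\theta(y-x)|\le\delta\}\big)>\delta^\beta\Big\}.
\end{equation}
\end{theorem}

We obtain $\epsilon$ by compactness. Unlike the exponents in \cite[Theorem 2.1]{GGW24} it is not explicit, which makes no difference to Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{discrete}]
By \eqref{trivial} only the lower bound is needed, and we may assume $\dim(E)>0$. Take $0<\beta<\min\{\dim(E),m\}$ and $\beta<\alpha<\dim(E)$. Frostman's lemma \cite[Theorem 8.8]{Mat95} gives a probability measure $\mu$ with compact support in $E$ and a constant $C$ such that $\mu(B(x,r))\le Cr^\alpha$ for all $x$ and $r$. So Theorem \ref{discrete} applies with $\delta=2^{-\ell}$ for all large $\ell$.

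Let $\mu_\theta$ be the image of $\mu$ under $\pim_\theta$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $\theta$ there are an integer $\ell_0$ and a set $F\subset\pim_\theta(\supp(\mu))$ with $\mu_\theta(F)>0$ such that
\[
\mu_\theta(B(p,2^{-\ell}))\le2^{-\ell\beta}\qquad\text{for all }p\in F,\ \ell\ge\ell_0.
\]
A set of small diameter $r$ that meets $F$ then has $\mu_\theta$-measure at most $(2r)^\beta$. Hence $\mathcal H^\beta(F)>0$ and $\dim(\pim_\theta(E))\ge\beta$. Now let $\beta$ increase to $\min\{\dim(E),m\}$ through a sequence.
\end{proof}

To prove Theorem \ref{discrete} we use moving coordinates. For $z\in\R^n$ put
\[
z_i(\theta):=\langle z,\gamma^{(i)}(\theta)\rangle\quad(1\le i\le n+1),\qquad\text{so that}\quad z_i'=z_{i+1}\quad(1\le i\le n).
\]
By non-degeneracy and compactness there is $A\ge1$ such that, for all $z$ and $\theta$,
\begin{equation}\label{frame}
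\max_{i\le n+1}|z_i(\theta)|\le A|z|,\qquad |z|\le A\max_{i\le n}|z_i(\theta)|.
\end{equation}
Given a scale $\delta\in(0,1)$ and exponents $a\in\R^n$, possibly negative, define the box
\[
T^a_\theta:=\{z\in\R^n:\ |z_i(\theta)|\le\delta^{a_i}\text{ for }1\le i\le n\}.
\]
We think of $\mu(x+T_\theta^a)$ as $\delta^{H(a)}$, and write
\[
\Delta_i^h(a):=H(a+he_i)-H(a)
\]
for the cost of shrinking the $i$-th side by the factor $\delta^h$. Call $H:\R^n\to[0,\infty)$ a \emph{profile} if the following hold for all $a,b\in\R^n$ and $h,k>0$.
\begin{enumerate}
\item[(P1)] $0\le\Delta_i^h(a)\le h$ for $1\le i\le n$.
\item[(P2)] $H(a\vee b)+H(a\wedge b)\le H(a)+H(b)$.
\item[(P3)] If $j$ is leading for $b$, then
\[
H(b+he_j)\ge\min\big\{H(b)+h-2k,\ H(b+he_j+ke_{j+1})\big\}.
\]
\end{enumerate}
The first two say that $H$ is monotone, Lipschitz and submodular. The third says that if shrinking the $j$-th side is cheaper than it would be for Lebesgue measure, then afterwards the next side can be shrunk a little for free. The reason is that $z_j$ can be small unusually often only where its derivative $z_{j+1}$ is small too.

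\begin{proposition}\label{limit}
Let $\delta_\ell\in(0,1)$ tend to $0$, let $\mu_\ell$ be Borel probability measures on $[0,1]^n$, and let $G_\ell$ be Borel sets with $\PP_{\mu_\ell}(G_\ell)\ge\delta_\ell^{1/\ell}$. Then there are points $(x_\ell,\theta_\ell)\in G_\ell$ with $x_\ell\in\supp(\mu_\ell)$, a profile $H$, and a subsequence along which
\begin{equation}\label{conv}
\mu_\ell(x_\ell+CT^a_{\theta_\ell})=\delta_\ell^{H(a)+o(1)}\qquad\text{for each fixed }a\in\R^n,\ C\ge1.
\end{equation}
Here the boxes are taken at scale $\delta_\ell$.
\end{proposition}

The shapes that we compare are the concave non-increasing sequences
\[
K:=\{a\in\R^n:\ a_1\le1,\ \ 0\le g_1(a)\le\dots\le g_{n-1}(a)\}.
\]

\begin{proposition}[Minimum principle]\label{minimum}
Let $H$ be a profile and let $w\in(0,1)^n$. Then $\Psi(a):=H(a)-w\cdot a$ attains its minimum over $K$ at a point $s\one$ with $s\le1$.
\end{proposition}

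\begin{proof}[Proof of Theorem \ref{discrete} from Propositions \ref{limit} and \ref{minimum}]
Suppose that the statement fails for every $\epsilon=1/\ell$, $\ell\ge2$, with scale $\delta_\ell$, measure $\mu_\ell$ and set $G_\ell$ as in \eqref{bad}. Let $H$ be given by Proposition \ref{limit}. Since $T_\theta^{s\one}\subset B(0,A\delta^s)$, the bound \eqref{frostman} yields
\begin{equation}\label{diagonal}
H(s\one)\ge\alpha s\qquad(0\le s\le1).
\end{equation}
Define $a^*\in K$ by $a_i^*:=\min\{1,m+1-i\}$, so that $a^*=(1,\dots,1,0,-1,\dots)$ begins with $m$ ones. If $z=y-x$ with $x,y\in[0,1]^n$ and $|\pim_\theta z|\le\delta$, then $|z_i(\theta)|\le A\delta$ for $i\le m$ and $|z_i(\theta)|\le A\sqrt n$ for $i>m$. Thus $z\in A\sqrt n\,T_\theta^{a^*}$. As $(x_\ell,\theta_\ell)\in G_\ell$, it follows that $H(a^*)\le\beta$.

Pick $\beta<\beta'<\min\{\alpha,m\}$ and set $w_1=\dots=w_m=\beta'/m$. Take the remaining $w_i\in(0,1)$ so small that $w\cdot\one\le\alpha$ and $w\cdot a^*>\beta$. Then $\Psi(a^*)<0$. But $\Psi(s\one)\ge0$ for all $s\le1$, by \eqref{diagonal} when $s\ge0$ and by $H\ge0$ when $s<0$. This contradicts Proposition \ref{minimum}.
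\end{proof}

Sections \ref{sec:fixed} and \ref{sec:moving} prove averaged forms of (P1)--(P3). In both, $\delta\in(0,1)$ is arbitrary and $\mu$ is any Borel probability measure on $\R^n$. Section \ref{sec:output} deduces Proposition \ref{limit}. Section \ref{sec:min} proves Proposition \ref{minimum} and can be read independently.

\section{Box estimates: Fixed parameter}\label{sec:fixed}

Here $\theta$ is fixed and dropped from the notation.

\begin{claim}\label{fixed}
For $a,b\in\R^n$, $h>0$ and $1\le i\le n$,
\begin{align}
\int\frac{\mu(x+T^a)}{\mu(x+T^{a+he_i})}\,d\mu(x)&\lesssim\delta^{-h},\label{lip}\\
\int\frac{\mu(x+T^a)\,\mu(x+T^b)}{\mu(x+T^{a\vee b})\,\mu(x+3T^{a\wedge b})}\,d\mu(x)&\lesssim1.\label{submod}
\end{align}
\end{claim}

\begin{proof}[Proof of Claim \ref{fixed}]
Let $T$ be any of our boxes. A translate of $\frac12T$ is contained in $x+T$ for each of its points $x$. Therefore
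\begin{equation}\label{cover}
\int_Q\frac{d\mu(x)}{\mu(x+T)}\le N\qquad\text{if $Q$ is covered by $N$ translates of $\tfrac12T$}.
\end{equation}
By Fubini's theorem and the symmetry of $T^a$, the integral in \eqref{lip} equals
\[
\int\int_{y+T^a}\frac{d\mu(x)}{\mu(x+T^{a+he_i})}\,d\mu(y).
\]
Since $y+T^a$ is covered by $\lesssim\delta^{-h}$ translates of $\frac12T^{a+he_i}$, we get \eqref{lip}.

For \eqref{submod}, put $U:=T^{a\wedge b}$, which contains $T^a$ and $T^b$. The numerator is the $\mu\times\mu$ measure of the pairs $(y,y')$ for which $x$ lies in
\[
Q_{y,y'}:=(y+T^a)\cap(y'+T^b).
\]
For such a pair, $y'\in y+2U\subset x+3U$. So the integral in \eqref{submod} is at most
\[
\int\frac1{\mu(y+2U)}\int_{y+2U}\int_{Q_{y,y'}}\frac{d\mu(x)}{\mu(x+T^{a\vee b})}\,d\mu(y')\,d\mu(y).
\]
Looking at each moving coordinate separately, we see that $Q_{y,y'}$ lies in a translate of $T^{a\vee b}$. By \eqref{cover} the innermost integral is at most $2^n$, and hence so is the whole expression.
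\end{proof}

\section{Box estimates: Moving parameter}\label{sec:moving}

The next estimate is the only place where the relation $z_i'=z_{i+1}$ is used.

\begin{claim}\label{moving}
Let $j$ be leading for $b$, let $h,k>0$, and put
\[
S_\theta:=T_\theta^{b+he_j}\setminus T_\theta^{b+he_j+ke_{j+1}}.
\]
Then for every $x\in\supp(\mu)$,
\begin{equation}\label{trans}
\int_{-1}^1\frac{\mu(x+S_\theta)}{\mu(x+4T_\theta^b)}\,d\theta\lesssim\delta^{h-2k}.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{moving}]
Let $t:=g_j(b)\ge0$. Cut $[-1,1]$ into $\lesssim\delta^{-t-k}$ closed intervals of length at most $\delta^{t+k}/(4A^2)$. It suffices to show that each such interval $I$ contributes at most $4\delta^{t+h-k}$.

We first check that $T^b_\theta$ hardly moves on $I$. Fix $z\in\R^n$ and set
\[
M:=\max_{\theta\in I}\,\max_{i\le n}\,\delta^{-b_i}|z_i(\theta)|.
\]
All gaps of $b$ lie in $[0,t]$. So on $I$ we have $|z_i'|=|z_{i+1}|\le\delta^{b_i-t}M$ for $i<n$, while \eqref{frame} gives $|z_n'|\le A^2\delta^{b_n}M\le A^2\delta^{b_n-t}M$. Hence
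\begin{equation}\label{osc}
|z_i(\theta)-z_i(\theta')|\le\tfrac14\delta^{b_i+k}M\qquad(\theta,\theta'\in I,\ 1\le i\le n).
\end{equation}
In particular $\max_{i\le n}\delta^{-b_i}|z_i(\theta)|\ge M/2$ for every $\theta\in I$. As $z$ was arbitrary,
\begin{equation}\label{stable}
T_\theta^b\subset2T_{\theta'}^b\qquad(\theta,\theta'\in I).
\end{equation}

Now suppose that $z\in S_{\theta_0}$ for some $\theta_0\in I$. Then $z\in T^b_{\theta_0}$, so $M\le2$. Also $|z_{j+1}(\theta_0)|>\delta^{b_{j+1}+k}$, so \eqref{osc} gives $|z_j'|\ge\frac12\delta^{b_{j+1}+k}$ throughout $I$. Thus $z_j$ is monotone on $I$, and the part of $I$ where $|z_j|\le\delta^{b_j+h}$ has length at most $4\delta^{t+h-k}$. We have shown that
\begin{equation}\label{sublevel}
|\{\theta\in I:z\in S_\theta\}|\le4\delta^{t+h-k}\qquad\text{for every }z\in\R^n.
\end{equation}
Fix $\theta_I\in I$ and let $U:=2T^b_{\theta_I}$. By \eqref{stable}, $S_\theta\subset U\subset4T_\theta^b$ for all $\theta\in I$. By Fubini's theorem and \eqref{sublevel}, the contribution of $I$ is at most
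\[
\frac1{\mu(x+U)}\int_{x+U}|\{\theta\in I:y-x\in S_\theta\}|\,d\mu(y)\le4\delta^{t+h-k}.\qedhere
\]
\end{proof}

\section{Output of the box estimates}\label{sec:output}

\begin{proof}[Proof of Proposition \ref{limit}]
Enumerate the instances of \eqref{lip}, \eqref{submod} and \eqref{trans} in which $a,b,h,k$ are rational. Let $Z_{q,\ell}(x,\theta)\ge0$ be the integrand of the $q$-th instance, formed with $\delta_\ell$ and $\mu_\ell$, divided by the right hand side including its implicit constant. Each $Z_{q,\ell}$ has $\PP_{\mu_\ell}$-integral at most $1$, and hence so does $\sum_{q\ge1}2^{-q}Z_{q,\ell}$. We can therefore choose $(x_\ell,\theta_\ell)\in G_\ell$, with $x_\ell\in\supp(\mu_\ell)$, at which this sum is at most $2\delta_\ell^{-1/\ell}$. Then
\begin{equation}\label{pointwise}
Z_{q,\ell}(x_\ell,\theta_\ell)\le\delta_\ell^{-o(1)}\qquad\text{as $\ell\to\infty$, for each fixed }q.
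\end{equation}

Define $H_\ell:\R^n\to[0,\infty)$ by $\mu_\ell(x_\ell+T^a_{\theta_\ell})=\delta_\ell^{H_\ell(a)}$. It is non-decreasing in each variable. For large $\ell$ we have $H_\ell(-\one)=0$, because the corresponding box contains $[0,1]^n$. The instances of \eqref{pointwise} coming from \eqref{lip} say that
\[
H_\ell(a+he_i)\le H_\ell(a)+h+o(1)
\]
for rational $a$ and $h>0$. So $H_\ell(a)$ is bounded in $\ell$ for each $a$, and a diagonal subsequence converges at all points of $\Q^n$. The limit satisfies (P1) on $\Q^n$, so it extends to a Lipschitz function $H\ge0$ that satisfies (P1) on $\R^n$.

Given $a\in\R^n$ and $C\ge1$, take $a^-,a^+\in\Q^n$ with $a_i^-<a_i<a_i^+$ for all $i$. For large $\ell$ we have $T_{\theta_\ell}^{a^+}\subset CT_{\theta_\ell}^a\subset T_{\theta_\ell}^{a^-}$. Letting $\ell\to\infty$ and then $a^\pm\to a$ proves \eqref{conv}.

By \eqref{conv}, the instances of \eqref{pointwise} coming from \eqref{submod} give (P2) for rational $a,b$. Those coming from \eqref{trans} read
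\[
\mu_\ell\big(x_\ell+T_{\theta_\ell}^{b+he_j}\big)\le\delta_\ell^{h-2k-o(1)}\mu_\ell\big(x_\ell+4T_{\theta_\ell}^b\big)+\mu_\ell\big(x_\ell+T_{\theta_\ell}^{b+he_j+ke_{j+1}}\big),
\]
which gives (P3) for rational $b,h,k$. Rational points are dense in the set of $b$ for which $j$ is leading, so both properties extend to real parameters by continuity.
\end{proof}

\section{Proof of the minimum principle}\label{sec:min}

We prove Proposition \ref{minimum}. Applying (P2) to $b+he_i$ and $b'$ shows that
\begin{equation}\label{cheaper}
\Delta_i^h(b')\le\Delta_i^h(b)\qquad\text{whenever }b\le b'\text{ and }b_i=b_i'.
\end{equation}
That is, shrinking a side only gets cheaper once other sides have been shrunk.

On the closed set $K$ all coordinates are at most $1$ and $\Psi(a)\ge-w\cdot a$. So $\Psi(a)\to\infty$ as $|a|\to\infty$ in $K$, and the minimum is attained at some $a\in K$. Suppose for contradiction that $a$ is not a multiple of $\one$. Then $t:=g_{n-1}(a)>0$. Let $j$ be the first index with $g_j(a)=t$, so that $a_j,\dots,a_n$ is an arithmetic progression. Put $t':=g_{j-1}(a)$ if $j>1$ and $t':=0$ if $j=1$, and define
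\[
\rho:=\frac{t-t'}2>0,\qquad v:=\sum_{i>j}(i-j)e_i.
\]
Adding $\rho v$ to $a$ lowers the gaps $g_j,\dots,g_{n-1}$ to $t-\rho>t'$, so $a+\rho v\in K$. We will show that this costs nothing:
\begin{equation}\label{goal}
H(a+\rho v)\le H(a).
\end{equation}
Since $w\cdot v>0$, it follows that $\Psi(a+\rho v)<\Psi(a)$, which is the desired contradiction.

\medskip

Let $0<h<\rho$. Subtracting $he_j$ from $a$ lowers $g_j$ to $t-h$ and, if $j>1$, raises $g_{j-1}$ to $t'+h$. As $t'+h<t-h$, we have $a-he_j\in K$. So $\Psi(a)\le\Psi(a-he_j)$, that is,
\begin{equation}\label{back}
\Delta_j^h(a-he_j)\le w_jh.
\end{equation}
For $\tau\ge h$ define
\[
b(\tau):=a-h(e_j+\dots+e_n)+\tau v,\qquad u(\tau):=\Delta_j^h(b(\tau)).
\]
We have $b(\tau)\ge a-he_j$, with equality in the $j$-th coordinate. By \eqref{cheaper} and \eqref{back},
\begin{equation}\label{ubound}
0\le u(\tau)\le w_jh\qquad(\tau\ge h).
\end{equation}
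The gaps of $b(\tau)$ with index at least $j$ all equal $t-\tau$, and the earlier ones lie in $[0,t'+h]$. Hence
\begin{equation}\label{leading}
\text{each of $j,\dots,n-1$ is leading for $b(\tau)$ when $h\le\tau\le\rho$.}
\end{equation}
Set $N:=n3^n$, $\sigma:=(\rho-h)/L$ and $k:=N\sigma$, where the integer $L$ is so large that
\begin{equation}\label{ksmall}
w_jh<h-2k.
\end{equation}
This is possible because $w_j<1$.

\begin{claim}\label{step}
For $h\le\tau\le\rho$,
\[
H(b(\tau+\sigma))-H(b(\tau))\le n\big(u(\tau)-u(\tau+k)\big).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{step}]
Write $b=b(\tau)$. By \eqref{ubound} and \eqref{ksmall}, $H(b+he_j)<H(b)+h-2k$. Since $j$ is leading for $b$, property (P3) forces
\[
H(b+he_j)\ge H(b+he_j+ke_{j+1}).
\]
Subtracting $H(b)$ gives $u(\tau)\ge\Delta_{j+1}^k(b)+\Delta_j^h(b+ke_{j+1})$. Now $b+ke_{j+1}\le b(\tau+k)$, with equality in the $j$-th coordinate, so the last term is at least $u(\tau+k)$ by \eqref{cheaper}. Thus
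\begin{equation}\label{first}
\Delta_{j+1}^k(b)\le u(\tau)-u(\tau+k).
\end{equation}

We pass this bound on to the later coordinates. For $j<i<n$ and $r>0$, \eqref{leading} lets us apply (P3) at the index $i$, with $(3r,r)$ in place of $(h,k)$. Together with (P1) it gives
\[
\Delta_i^{3r}(b)\ge\min\{r,\Delta_{i+1}^r(b)\}=\Delta_{i+1}^r(b).
\]
Iterating this and using $3^{i-j-1}(i-j)\sigma\le k$, we find $\Delta_i^{(i-j)\sigma}(b)\le\Delta_{j+1}^k(b)$ for $j<i\le n$. Finally, move from $b$ to $b(\tau+\sigma)=b+\sigma v$ one coordinate at a time. By \eqref{cheaper},
\[
H(b+\sigma v)-H(b)\le\sum_{i>j}\Delta_i^{(i-j)\sigma}(b)\le n\Delta_{j+1}^k(b),
\]
and \eqref{first} completes the proof.
\end{proof}

Sum Claim \ref{step} over $\tau=h+q\sigma$ for $0\le q<L$. Since $k=N\sigma$, both sides telescope, and \eqref{ubound} gives
\[
H(b(\rho))-H(b(h))\le n\sum_{q=0}^{N-1}\big(u(h+q\sigma)-u(\rho+q\sigma)\big)\le nNh.
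\]
The numbers $N$ and $\rho$ do not depend on $h$. As $h\to0$ we have $b(h)\to a$ and $b(\rho)\to a+\rho v$, so \eqref{goal} follows from the continuity of $H$. This proves Proposition \ref{minimum}, and with it Theorems \ref{discrete} and \ref{main}. \qed

\end{document}
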